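\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\bfa{{\mathbf a}}\def\bfb{{\mathbf b}}\def\bfg{{\mathbf g}}
\def\bfh{{\mathbf h}}\def\bfw{{\mathbf w}}\def\bfy{{\mathbf y}}
\def\bfz{{\mathbf z}}\def\bfL{{\mathbf L}}
\def\bfalp{{\boldsymbol\alpha}}\def\bfsig{{\boldsymbol\sigma}}
\def\bftau{{\boldsymbol\tau}}\def\bfzet{{\boldsymbol\zeta}}
\def\bfnu{{\boldsymbol\nu}}
\def\N{{\mathbb N}}\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}
\def\le{\leqslant}\def\ge{\geqslant}\def\d{{\,{\rm d}}}

\begin{document}
\title[Rational planes and the Fano threshold]{Rational planes on diagonal hypersurfaces and the Fano threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D72, 11E76, 11P05, 11P55, 14G12}
\keywords{Hardy-Littlewood method, Hasse principle, linear spaces, Waring's problem for forms}

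\begin{abstract}
Fix $m\ge 3$, let $F$ be a rational form of degree $k$ in $m$ variables, and let $c_1,\ldots,c_s$ be non-zero integers. When $s\ge (1+o(1))\binom{k+m-1}{m}$, we show that the equation $c_1L_1^k+\ldots+c_sL_s^k=F$ has a non-singular solution in rational linear forms whenever it has one in real linear forms. The case $F=0$ is a Hasse principle for planes, and for linear spaces of higher dimension, on diagonal hypersurfaces. As $k\to\infty$, the number of summands is half of that imposed by the convexity barrier, and matches the point at which the variety of linear spaces becomes Fano.
\end{abstract}
\maketitle

\section{Introduction}
Linear spaces have had a place in Diophantine analysis since Brauer \cite{Bra1945} and Birch \cite{Bir1957} used them to diagonalise systems of forms. Finding a linear space on a hypersurface is a special case of representing one form by another. When the representing form is diagonal, this is Waring's problem for forms, raised by Davenport and studied by Ellison \cite{Ell1969}, Arkhipov and Karatsuba \cite{AK1987}, and Parsell \cite{Par2001,Par2009}. General forms are treated by Brandes \cite{Bra2014}. The circle method, as usually applied, needs the number of unknowns to exceed twice the sum of the degrees of the equations. Wooley \cite{Woo2023} passed this convexity barrier, by one variable, for lines on affine diagonal hypersurfaces. Geometry suggests that half as many variables should be enough. Our purpose is to confirm this, asymptotically in the degree, for the existence of planes and of linear spaces of any higher dimension.

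We first fix some notation. Let $k\ge 3$ and $m\ge 2$, and write $V_m$ for the space of forms of degree $k$ in $t_1,\ldots,t_m$. Put
\[
r=\dim V_m=\binom{k+m-1}{m-1}\quad\text{and}\quad S=S_m=\frac{kr}{m}=\binom{k+m-1}{m}.
\]
Given non-zero integers $c_1,\ldots,c_s$ and a form $F\in V_m(\Q)$, we seek linear forms $L_1,\ldots,L_s$ in $t_1,\ldots,t_m$ with
\begin{equation}\label{1.1}
c_1L_1^k+\ldots+c_sL_s^k=F.
\end{equation}
This is a system of $r$ equations of degree $k$ in $ms$ unknowns. A solution is {\it non-singular} when the Jacobian matrix has rank $r$, that is, when the forms $t_jL_i^{k-1}$ span $V_m$. A non-singular solution with $F=0$ parametrises a linear space of projective dimension $m-1$ on the hypersurface $c_1x_1^k+\ldots+c_sx_s^k=0$, and gives a smooth point of the variety of such spaces. The choice $F=nt_1^k$ leads to the affine hypersurfaces of \cite{Woo2023}.

Two thresholds govern \eqref{1.1}. The unknowns outnumber the sum of the degrees when $s>S$. Correspondingly, the variety of $(m-1)$-planes on a hypersurface of degree $k$ in $\mathbb P^{s-1}$, when smooth of the expected dimension, has canonical bundle $\mathscr O(S-s)$ (see \cite{DM1998}). It is thus Fano for $s>S$, and of general type for $s<S$. Square-root cancellation, on the other hand, is of use only for $s>2S$. When $m=2$ one has $2S=k(k+1)$, the number of variables in \cite{Woo2023}.

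\begin{theorem}\label{t1.1}
For each $m\ge 3$ there is a number $C_m$ with the following property. Suppose that $k\ge 3$ and
\begin{equation}\label{1.2}
s\ge \Bigl(1+C_m\frac{\log\log k}{\log k}\Bigr)\binom{k+m-1}{m}.
\end{equation}
Let $c_1,\ldots,c_s$ be non-zero integers, and let $F\in V_m(\Q)$. If the equation \eqref{1.1} has a non-singular real solution, then it has a non-singular rational solution.
\end{theorem}

We make several comments on this conclusion. First, the coefficients and the form $F$ are arbitrary, and there is no $p$-adic hypothesis. We check in \S6 that the real hypothesis is automatic when $k$ is odd, and also when at least $r$ coefficients have each sign. For even $k$ and positive coefficients, it holds whenever $F$ is interior to the cone generated by the $k$-th powers of real linear forms. Thus every rational ternary form of odd degree $k$ is a sum of $(\frac16+o(1))k^3$ $k$-th powers of rational linear forms. The same is true, for even $k$, of the form $(t_1^2+t_2^2+t_3^2)^{k/2}$.

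Next we compare earlier approaches. One may fix $r$ linear forms whose $k$-th powers span $V_m$, and solve $r$ separate diagonal equations. In view of the linear bound in Waring's problem due to Chow and Dietmann \cite{CD2026}, this can give the right order of magnitude in $k$, but even perfect square-root cancellation would leave it needing $2mS$ summands. One may instead use the mean value estimates for multidimensional Weyl sums of Parsell, Prendiville and Wooley \cite{PPW2013}, made sharp by Guo and Zhang \cite{GZ2019}. Applied directly, these call for a number of summands of order $k^{m+1}$. If the coefficients of $t_1$ are fixed in advance, then the relevant $s$-th moment is smaller, but it cannot have the expected size unless $s\ge 2S$. We know of no earlier treatment of \eqref{1.1}, for fixed $m$ and large $k$, that goes below $2S$ by a constant factor.

For linear spaces we also obtain a quantitative statement. In \cite{Woo2023} one counts lines through a fixed point, and here we count, when $m=3$, planes through a fixed line.

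\begin{theorem}\label{t1.2}
Under the hypotheses of Theorem \ref{t1.1}, suppose that $F$ does not involve $t_m$. Then there are rational linear forms $\ell_1,\ldots,\ell_s$ in $t_1,\ldots,t_{m-1}$ such that, for all large $B$, the number of $\bfz\in\Z^s\cap[-B,B]^s$ for which $L_i=\ell_i+z_it_m$ $(1\le i\le s)$ is a non-singular solution of \eqref{1.1} is $\gg B^{s-S}$.
\end{theorem}

The equations satisfied by $\bfz$ have total degree $S$, so the exponent $s-S$ is that predicted by the circle method. Both theorems rest on a conclusion about integral representations. Write $W_m$ for the space of forms in $V_m$ divisible by $t_m$, and put
\[
n_m=S_m+\tfrac12k(k+1)+4\binom{k+m-3}{m-2}+4.
\]

\begin{theorem}\label{t1.3}
Let $m\ge 2$ and $n=n_m$, and let $c_1,\ldots,c_n$ be non-zero integers. There exist integral linear forms $\ell_1,\ldots,\ell_n$ in $t_1,\ldots,t_{m-1}$, an integral form $G_0\in W_m$ and $\Delta\in\N$ with the following property. Let $X$ be large, and let $G\in W_m$ be any integral form such that $G\equiv G_0\pmod\Delta$, and the coefficients of $G(t_1,\ldots,t_{m-1},t_m/X)-G_0$ are at most $1/\Delta$ in absolute value. Then the equation
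\begin{equation}\label{1.3}
\sum_{i=1}^nc_i\bigl((\ell_i+z_it_m)^k-\ell_i^k\bigr)=G
\end{equation}
has $\gg X^{n-S}$ integral solutions with $|\bfz|\ll X$.
\end{theorem}

There are $\gg X^S$ eligible forms $G$, so no such statement can hold with $n<S$. For each $m\ge 3$, therefore, the number of variables in Theorem \ref{t1.3} is asymptotically best possible. Theorem \ref{t1.1} is optimal only in the geometric sense described above, as we do not show that it fails for $s<S$. We stress also that our solutions lie on a proper subvariety, so that we obtain neither weak approximation nor an asymptotic formula, and that the method gains nothing for lines.

We outline the argument in the case $m=3$. With $\ell_i=t_1+a_it_2$, the equation \eqref{1.3} prescribes the sums
\[
\sum_{i=1}^n c_ia_i^lz_i^j\quad (j\ge 1,\ l\ge 0,\ j+l\le k).
\]
For $0\le a<k$, we give the value $a_i=a$ to a block of slightly more than $\frac12(k-a)(k-a+1)$ indices. After interpolation, this block must solve an inhomogeneous Vinogradov system of degree $k-a$. It has enough variables to do so for almost all right hand sides. Passing from almost all to all ordinarily doubles the number of variables. However, one further block, with $a_i=-1$, moves the right hand sides of all $k$ systems at once, and so the cost of doubling is paid for a single block. The blocks also disturb one another through their higher power sums, over which we have no control. This disturbance turns out to be triangular, and hence harmless.

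The use of exceptional sets to gain on the convexity barrier, in systems having a block structure, is in the spirit of work of Br\"udern and Wooley \cite{BW2014}. Placing points on lines so as to lower the degree step by step is the Horace method of polynomial interpolation (see \cite{AH1995}).

The plan of the paper is as follows. In \S2 we bound the exceptional set for a single Vinogradov system, and in \S3 we prove Theorem \ref{t1.3}. We show in \S4 that $o(S)$ summands represent every form over every field $\Q_p$. These conclusions are combined in \S5 to prove Theorems \ref{t1.1} and \ref{t1.2}. The real condition is discussed in \S6.

Our main parameter is $X$. Constants implicit in estimates involving $X$ or $B$ may depend on $k$, $m$, the coefficients and other fixed data. We write $e(z)=e^{2\pi iz}$, use $\|\theta\|$ for the distance from $\theta$ to $\Z$ and $|\cdot|$ for the maximum norm, and put $K_d=d(d+1)/2$.

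\section{An exceptional set estimate}
It is convenient to treat real and $p$-adic approximation together. Each coordinate of the vectors below carries a weight. The variables $z_i$ have weight $1$, and a sum of $j$-th powers has weight $j$. We say that an integral vector $\bfh$ is {\it $\Delta$-close} to a fixed integral vector $\bfh^0$ when each coordinate $h$, of weight $j$ say, satisfies
\[
h\equiv h^0\pmod\Delta\quad\text{and}\quad |X^{-j}h-h^0|\le 1/\Delta.
\]
This condition becomes stronger when $\Delta$ is replaced by a multiple. Moreover, given $\Delta$ and a weighted homogeneous integral polynomial $\phi$, there is a $\Delta'$, independent of $X$, such that $\phi(\bfh)$ is $\Delta$-close to $\phi(\bfh^0)$ whenever $\bfh$ is $\Delta'$-close to $\bfh^0$.

In this section we fix $d\ge 1$ and put $K=K_d$ and $n=K+4$. We also fix non-zero integers $c_1,\ldots,c_n$, a vector $\bfz^0\in\Z^n$ with distinct coordinates, and $\Delta\in\N$. Define $\bfsig=(\sigma_1,\ldots,\sigma_d)$ by
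\[
\sigma_j(\bfz)=c_1z_1^j+\ldots+c_nz_n^j.
\]
Let $R(\bfh)$ be the number of vectors $\bfz$ that are $\Delta$-close to $\bfz^0$ and satisfy $\bfsig(\bfz)=\bfh$. Given a multiple $Q$ of $\Delta$ and a number $\eta\in(0,1]$, we compare $R(\bfh)$ with the average
\[
R^*(\bfh)=\frac1{\#\mathscr G}\sum_{\bfg\in\mathscr G}R(\bfh+\bfg),\quad\text{where}\quad
\mathscr G=\{\bfg\in Q\Z^d:|g_j|\le\eta X^j\ (1\le j\le d)\}.
\]

Two standard results are needed. The first is the supercritical case of Vinogradov's mean value theorem. For each integer $v>K$, one has
\begin{equation}\label{2.1}
\int_{[0,1)^d}\Bigl|\sum_{|x|\le X}e(\alpha_1x+\ldots+\alpha_dx^d)\Bigr|^{2v}\d\bfalp\ll X^{2v-K}.
\end{equation}
This is classical for $d\le 2$, and for $d\ge 3$ we refer to \cite{BDG2016,Woo2016,Woo2019}. The second is a form of Weyl's inequality (see \cite[Proposition 4.3]{GT2012}). For each $\delta>0$ there is a number $T=T(\delta,d)$ such that, whenever
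\[
\Bigl|\sum_{1\le x\le N}e(\beta_1x+\ldots+\beta_dx^d)\Bigr|\ge\delta N,
\]
some natural number $q\le T$ satisfies $\|q\beta_j\|\le TN^{-j}$ $(1\le j\le d)$.

\begin{lemma}\label{l2.1}
For each $\delta\in(0,1)$, one may choose $Q$ and $\eta$ so that, for all large $X$,
\[
\sum_{\bfh\in\Z^d}|R(\bfh)-R^*(\bfh)|^2\ll\delta^2X^{2n-K}.
\]
The implicit constant is independent of $\delta$.
\end{lemma}

\begin{proof}
Let $f_i(\bfalp)$ be the sum of $e(c_i(\alpha_1z+\ldots+\alpha_dz^d))$ over the integers $z$ that are $\Delta$-close to $z_i^0$. By Parseval's identity, the sum to be estimated is equal to
\begin{equation}\label{2.2}
\int_{[0,1)^d}|f_1(\bfalp)\cdots f_n(\bfalp)|^2|1-\psi(\bfalp)|^2\d\bfalp,
\end{equation}
where $\psi(\bfalp)$ is the mean of $e(\bfalp\cdot\bfg)$ over $\bfg\in\mathscr G$.

Suppose that $|f_1(\bfalp)|\ge\delta X$. The variable of summation may be written as $z=z'+\Delta x$, with $z'\ll X$ and $1\le x\le N$, where $N\asymp X$. If $\beta_l$ is the coefficient of $x^l$ in the phase, then
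\[
c_1\Delta^d\alpha_j=\sum_{l=j}^d\binom lj\Delta^{d-l}(-z')^{l-j}\beta_l.
\]
Weyl's inequality therefore supplies a natural number $T$, independent of $X$ and $\bfalp$, and a natural number $q\le T$, with $\|q\alpha_j\|\le TX^{-j}$ $(1\le j\le d)$. Take $Q=\Delta\cdot T!$ and $\eta=\delta/T$. Then $\|\alpha_jg_j\|\le\delta$ for all $\bfg\in\mathscr G$, whence $1-\psi(\bfalp)\ll\delta$.

It follows that $f_1(\bfalp)(1-\psi(\bfalp))\ll\delta X$ for every $\bfalp$. By H\"older's inequality, orthogonality and \eqref{2.1} with $v=n-1$, the integral of $|f_2\cdots f_n|^2$ is $O(X^{2n-2-K})$. The lemma now follows from \eqref{2.2}.
\end{proof}

\begin{lemma}\label{l2.2}
There exist $\Delta'\in\N$ and $\kappa>0$, independent of $Q$ and $\eta$, such that $R^*(\bfh)\ge 2\kappa X^4$ whenever $\bfh$ is $\Delta'$-close to $\bfsig(\bfz^0)$ and $X$ is large in terms of $Q$ and $\eta$.
\end{lemma}

\begin{proof}
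We count lattice points in each residue class modulo $Q$ by Lipschitz's principle \cite{Dav1951}. Since $\#\mathscr G\sim(2\eta/Q)^dX^K$, we find, uniformly in $\bfh$, that
\[
R^*(\bfh)=\bigl(\chi(Q)\chi_\infty+o(1)\bigr)X^{n-K},
\]
where
\begin{align*}
\chi(Q)&=Q^{d-n}\#\{\bfz\bmod Q:\ \bfz\equiv\bfz^0\ ({\rm mod}\ (Q,\Delta)),\ \bfsig(\bfz)\equiv\bfh\ ({\rm mod}\ Q)\},\\
\chi_\infty&=(2\eta)^{-d}\,{\rm vol}\{\bfzet:\ |\bfzet-\bfz^0|\le1/\Delta,\ |\sigma_j(\bfzet)-X^{-j}h_j|\le\eta\ (1\le j\le d)\}.
\end{align*}
The Jacobian matrix $(jc_iz_i^{j-1})$ has rank $d$ at $\bfz^0$. By the implicit function theorem, one therefore has $\chi_\infty\gg1$ uniformly in $\eta$, provided that $\Delta'$ is large.

The function $\chi$ is multiplicative. Let $p_0$ be a large constant, exceeding $d$, $\Delta$ and each $|c_i|$, and consider a prime $p>p_0$. By Weil's bound, the congruences $\bfsig(\bfz)\equiv\bfh\pmod p$ have $p^{n-d}+O(p^{n/2})$ solutions. A singular solution has fewer than $d$ distinct coordinates, so there are $O(p^{d-1})$ of these. Since $n=K_d+4\ge 2d+3$, Hensel's lemma gives $\chi(p^l)\ge 1-O(p^{-3/2})$, uniformly in $l$ and $\bfh$.

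When $p\le p_0$, Hensel's lemma at $\bfz^0$ supplies an integer $\nu_p$ with the following property. If $\bfh\equiv\bfsig(\bfz^0)\pmod{p^{\nu_p}}$, then every choice of $z_i\equiv z_i^0\pmod{p^{\nu_p}}$ for $d<i\le n$ extends to a solution $\bfz\in\bfz^0+\Delta\Z_p^n$ of $\bfsig(\bfz)=\bfh$. Thus $\chi(p^l)\ge p^{-\nu_p(n-d)}$ for all $l$. On taking $\Delta'$ divisible by $p^{\nu_p}$ for each $p\le p_0$, we conclude that $\chi(Q)\gg 1$ uniformly in $Q$.
\end{proof}

\begin{lemma}\label{l2.3}
There exist $\Delta'\in\N$ and $\kappa>0$ such that $R(\bfh)\ge\kappa X^4$ for all but $o(X^{K_d})$ of the vectors $\bfh$ that are $\Delta'$-close to $\bfsig(\bfz^0)$.
\end{lemma}

\begin{proof}
By Lemma \ref{l2.2}, each exception contributes at least $\kappa^2X^8$ to the sum in Lemma \ref{l2.1}. The number of exceptions is thus $O(\delta^2X^{K})$ for large $X$, and $\delta$ is arbitrary.
\end{proof}

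\section{A triangular system of equations}
In this section we prove Theorem \ref{t1.3}. For $\bfb=(b_2,\ldots,b_{m-1})\in\Z^{m-2}$, write
\[
\ell_\bfb=t_1+b_2t_2+\ldots+b_{m-1}t_{m-1}\quad\text{and}\quad d(\bfb)=k-b_2-\ldots-b_{m-1}.
\]
For $0\le j\le k$, let $\mathscr A_j$ be the set of $\bfa\in\Z_{\ge0}^{m-2}$ with $d(\bfa)\ge j$. It has $\binom{k-j+m-2}{m-2}$ elements. When $m=2$, its only element is the empty vector. For $\bfa\in\mathscr A_j$, we define the integer-valued polynomial
\[
\lambda_{\bfa,j}(\bfb)=\binom{d(\bfb)-j}{d(\bfa)-j}\prod_{l=2}^{m-1}\binom{b_l}{a_l}.
\]

\begin{lemma}\label{l3.1}
Let $0\le j\le k$. For $\bfa,\bfb\in\mathscr A_j$, the number $\lambda_{\bfa,j}(\bfb)$ is $1$ when $\bfa=\bfb$, and is otherwise $0$. The forms $\ell_\bfa^{k-j}$ $(\bfa\in\mathscr A_j)$ are a basis for the forms of degree $k-j$ in $t_1,\ldots,t_{m-1}$, and for every $\bfb\in\Z^{m-2}$ one has
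\[
\ell_\bfb^{k-j}=\sum_{\bfa\in\mathscr A_j}\lambda_{\bfa,j}(\bfb)\ell_\bfa^{k-j}.
\]
Finally, the integers $\lambda^*_{\bfa,j}=\lambda_{\bfa,j}(-1,\ldots,-1)$ are non-zero.
\end{lemma}

\begin{proof}
If $\bfb\in\mathscr A_j$ and $\lambda_{\bfa,j}(\bfb)\ne0$, then $b_l\ge a_l$ for each $l$ and $d(\bfb)\ge d(\bfa)$, which forces $\bfb=\bfa$. This gives the first assertion. By a count of dimensions, the $\lambda_{\bfa,j}$ are then the Lagrange basis, with nodes $\mathscr A_j$, for the polynomials of degree at most $k-j$. Since $\ell_\bfb^{k-j}$ is such a polynomial in $\bfb$, the displayed identity follows. The powers $\ell_\bfb^{k-j}$ span all forms of degree $k-j$, so another count of dimensions shows that the $\ell_\bfa^{k-j}$ are a basis. Lastly, one has $\lambda^*_{\bfa,j}=\pm\binom{k-j+m-2}{d(\bfa)-j}\ne0$.
\end{proof}

Write $\mathscr A=\mathscr A_1$, and observe that
\[
\sum_{\bfa\in\mathscr A}K_{d(\bfa)}=\sum_{j=1}^kj\binom{k-j+m-2}{m-2}=S.
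\]
We may therefore divide the $n=n_m$ indices into blocks $I_\bfa$ $(\bfa\in\mathscr A)$, of size $K_{d(\bfa)}+4$, and one more block $I_*$, of size $K_k+4$. We call $d(\bfa)$ the {\it degree} of $I_\bfa$. Put $\ell_i=\ell_\bfa$ for $i\in I_\bfa$, and $\ell_i=\ell_{(-1,\ldots,-1)}$ for $i\in I_*$. We write $\bfz_\bfa$ and $\bfz_*$ for the corresponding parts of $\bfz$, and set
\[
\sigma_{\bfa,j}(\bfz_\bfa)=\sum_{i\in I_\bfa}c_iz_i^j\quad\text{and}\quad\sigma_{*,j}(\bfz_*)=\sum_{i\in I_*}c_iz_i^j\quad(1\le j\le k).
\]

By Lemma \ref{l3.1}, each $G\in W_m$ has a unique expansion
\[
G=\sum_{\bfa\in\mathscr A}\sum_{j=1}^{d(\bfa)}h_{\bfa,j}\binom kj\ell_\bfa^{k-j}t_m^j.
\]
The same lemma shows that, with auxiliary unknowns $y_1,\ldots,y_k$, the equation \eqref{1.3} is equivalent to the system
\begin{align}
\sigma_{*,j}(\bfz_*)&=y_j\quad(1\le j\le k),\label{3.1}\\
\sigma_{\bfa,j}(\bfz_\bfa)&=\tau_{\bfa,j}\quad(\bfa\in\mathscr A,\ 1\le j\le d(\bfa)),\label{3.2}
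\end{align}
in which
\begin{equation}\label{3.3}
\tau_{\bfa,j}=h_{\bfa,j}-\lambda^*_{\bfa,j}y_j-\sum_{\substack{\bfb\in\mathscr A\\ d(\bfb)<j}}\lambda_{\bfa,j}(\bfb)\sigma_{\bfb,j}(\bfz_\bfb).
\end{equation}
The essential point is that the last sum involves only blocks of degree less than $j$.

\begin{proof}[The proof of Theorem \ref{t1.3}]
Put $\bfz^0=(1,2,\ldots,n)$. Let $G_0$, $\bfh^0$, $\bfy^0$ and $\bftau^0_\bfa$ be the values of $G$, $\bfh$, $\bfy$ and $\bftau_\bfa$ for which $\bfz^0$ is a solution. All are integral. We give $h_{\bfa,j}$, $y_j$ and $\tau_{\bfa,j}$ the weight $j$. The passage from the coefficients of $G$ to $\bfh$ is a fixed rational linear map respecting weights. It therefore suffices to obtain the required number of solutions whenever $\bfh$ is $\Delta$-close to $\bfh^0$, for some $\Delta$.

We begin by choosing moduli $\Delta_k,\Delta_{k-1},\ldots,\Delta_0$, in this order, starting from $\Delta_k=1$. Suppose that $d\ge 1$ and that $\Delta_d$ has been chosen. Apply Lemma \ref{l2.3}, with modulus $\Delta_d$, to each block $I_\bfa$ of degree $d$, and let $\Delta_d'$ be a common multiple of the resulting moduli. The expression \eqref{3.3} is a weighted homogeneous integral polynomial. Hence there is a multiple $\Delta_{d-1}$ of $\Delta_d$ with the following property. If $\bfh$, $\bfy$ and the vectors $\bfz_\bfb$ with $d(\bfb)<d$ are $\Delta_{d-1}$-close to $\bfh^0$, $\bfy^0$ and $\bfz^0_\bfb$, then $\bftau_\bfa$ is $\Delta_d'$-close to $\bftau_\bfa^0$ for each block of degree $d$. Finally, apply Lemma \ref{l2.3} to $I_*$, with degree $k$ and modulus $1$, to obtain a modulus $\Delta_*'$. Put $\Delta=\Delta_0\Delta_*'$, and let $\kappa$ be the least of the constants arising in these applications.

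Call $\bftau\in\Z^{d(\bfa)}$ {\it good} for $I_\bfa$ if the equations $\sigma_{\bfa,j}(\bfz_\bfa)=\tau_j$ $(1\le j\le d(\bfa))$ have at least $\kappa X^4$ solutions that are $\Delta_{d(\bfa)}$-close to $\bfz^0_\bfa$. For each good vector, fix an ordering of these solutions. Let $\mathscr Y$ be the set of $\bfy\in\Z^k$ that are $\Delta$-close to $\bfy^0$, so that $\#\mathscr Y\asymp X^{K_k}$.

Now fix a vector $\bfh$ that is $\Delta$-close to $\bfh^0$, and natural numbers $\nu_\bfa\le\kappa X^4$ $(\bfa\in\mathscr A)$. For each $\bfy\in\mathscr Y$, we define vectors $\bfz_\bfa(\bfy)$ in increasing order of degree. When the blocks of degree less than $d(\bfa)$ have been treated, the formula \eqref{3.3} determines $\bftau_\bfa(\bfy)$. If this vector is good, let $\bfz_\bfa(\bfy)$ be the $\nu_\bfa$-th solution attached to it. Otherwise, let $\bfz_\bfa(\bfy)$ be some vector, independent of $\bfy$, that is $\Delta_{d(\bfa)}$-close to $\bfz^0_\bfa$. Our choice of moduli ensures that $\bftau_\bfa(\bfy)$ is always $\Delta'_{d(\bfa)}$-close to $\bftau^0_\bfa$.

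By induction on the degree, the vector $\bfz_\bfb(\bfy)$ depends only on $y_1,\ldots,y_{d(\bfb)}$. It follows from \eqref{3.3} that
\[
\tau_{\bfa,j}(\bfy)=-\lambda^*_{\bfa,j}y_j+\phi_{\bfa,j}(y_1,\ldots,y_{j-1}),
\]
for certain functions $\phi_{\bfa,j}$. Write $d=d(\bfa)$. Since $\lambda^*_{\bfa,j}\ne0$, the map from $(y_1,\ldots,y_d)$ to $\bftau_\bfa(\bfy)$ is injective, whatever these functions may be. By Lemma \ref{l2.3}, the number of $\bfy\in\mathscr Y$ for which $\bftau_\bfa(\bfy)$ is not good is consequently at most
\[
o(X^{K_d})\cdot O(X^{K_k-K_d})=o(X^{K_k}),
\]
uniformly in $\bfh$ and $\bfnu$. Likewise, for all but $o(X^{K_k})$ vectors $\bfy\in\mathscr Y$, the system \eqref{3.1} has at least $\kappa X^4$ solutions with $|\bfz_*|\ll X$. The number of blocks is fixed, so $\gg X^{K_k}$ vectors $\bfy$ avoid all of these exceptional sets. Each yields at least $\kappa X^4$ solutions of \eqref{3.1} and \eqref{3.2}.

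A solution obtained in this way determines $\bfy$ and each $\bftau_\bfa$, and hence determines $\bfnu$. On summing over $\bfnu$, we therefore obtain $\gg X^{4\#\mathscr A+K_k+4}=X^{n-S}$ distinct solutions, all with $|\bfz|\ll X$.
\end{proof}

\section{The analysis of the $p$-adic problem}
Theorem \ref{t1.3} applies only to forms in a certain congruence class. We remove this restriction by means of $o(S)$ additional summands, which must suffice for every prime and every choice of coefficients. We begin with a simple version of the argument of Davenport and Lewis \cite{DL1963}.

\begin{lemma}\label{l4.1}
Let $p$ be a prime number.
\begin{enumerate}
\item[(a)] Among any $4j^2$ non-zero elements of $\Q_p$, there are $4j$ which are the coefficients of a diagonal form of degree $j$ having a non-trivial zero over $\Q_p$.
\item[(b)] Any $g$ diagonal forms over $\Q_p$, of degrees $1,2,\ldots,g$, in $4^g(g!)^2$ variables have a non-trivial common zero.
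\end{enumerate}
\end{lemma}

\begin{proof}
In (a), choose $4j$ elements whose valuations are congruent modulo $j$. After rescaling, we may suppose that they are units $c_1,\ldots,c_{4j}$. Let $p^\tau\|j$, and put $\gamma=\tau+1$ for odd $p$, and $\gamma=\tau+2$ for $p=2$. The number $\omega$ of $j$-th powers among the units modulo $p^\gamma$ satisfies $4j\omega\ge p^\gamma$. By the Cauchy-Davenport-Chowla theorem \cite[Lemma 2.14]{Vau1997}, the sums $\sum c_ix_i^j$ with $p\nmid x_1$ cover at least $\min\{p^\gamma,4j\omega\}$ classes modulo $p^\gamma$. They thus include $0$, and such a solution lifts to $\Z_p$.

For (b) we use induction, the case $g=0$ being trivial. Divide the variables into $4g^2$ equal sets, and solve the first $g-1$ equations non-trivially on each. Every linear combination of these solutions satisfies the same equations. The last equation is diagonal in the $4g^2$ multipliers, and either has a zero coefficient or is soluble by (a).
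\end{proof}

Let $g\ge 0$ be the largest integer with $(g+1)4^g(g!)^2\le k$, so that $g+1\gg\log k/\log\log k$. Put
\[
M_0=\Bigl\lceil\frac{k+1}{g+1}\Bigr\rceil,\quad M=M_0\binom{k+m-2}{m-2}\quad\text{and}\quad u=5kM+4k^2.
\]
When $m\ge3$, one has
\begin{equation}\label{4.1}
2r\le u\ll_m k^m\frac{\log\log k}{\log k}.
\end{equation}

\begin{lemma}\label{l4.2}
Let $p$ be a prime number, and let $c_1,\ldots,c_u\in\Q_p\setminus\{0\}$. Then every form in $V_m(\Q_p)$ is equal to $c_1L_1^k+\ldots+c_uL_u^k$ for some linear forms $L_i$ over $\Q_p$.
\end{lemma}

\begin{proof}
By repeated use of Lemma \ref{l4.1}(a), we find $M$ disjoint sets $J$ of $4k$ indices for which the form $\sum_{i\in J}c_iy_i^k$ has a non-trivial zero. Such a zero is non-singular, so this form represents a neighbourhood of $0$, and hence, by homogeneity, all of $\Q_p$. To each set $J$ we attach a set $J'$ of $k$ further indices, all of these sets being disjoint. For the indices left over we take $L_i=0$.

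Consider one pair $J,J'$. Lemma \ref{l4.1}(b) provides $g+1$ non-trivial solutions, with disjoint supports, of the system
\[
\sum_{i\in J'}c_i\theta_i^j=0\quad(1\le j\le g).
\]
By scaling and adding these, we obtain a solution in which each of $1,2,\ldots,g+1$ occurs as a coordinate. Put $y_i=1$ for $i\in J'$. For $i\in J$ put $\theta_i=0$, and choose $y_i$ so that $\sum_{i\in J}c_iy_i^k=-\sum_{i\in J'}c_i$. Then the moments
\[
\mu_j=\sum_{i\in J\cup J'}c_iy_i^k\theta_i^j\quad(0\le j\le k)
\]
vanish for $0\le j\le g$. Now vary $y_i$ at $g+1$ indices where $\theta_i=1,\ldots,g+1$. The corresponding numbers $c_iy_i^k$ take all values near $c_i$. By the non-vanishing of the Vandermonde determinant, the vector $(\mu_0,\ldots,\mu_g)$ therefore takes every value in $p^N\Z_p^{g+1}$, for some $N$, and the higher moments are affine linear functions of this vector. We may take the same $N$ for every pair.

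Label the $M$ pairs by $(\bfa,\beta)$, with $\bfa\in\mathscr A_0$ and $1\le\beta\le M_0$. Let $\rho\in\Z_p$ be small and non-zero. On the pair with label $(\bfa,\beta)$, we set
\[
L_i=y_i\bigl(\ell_\bfa+(\beta+\rho\theta_i)t_m\bigr),
\]
and we prescribe $\mu_j=\rho^{g-j}\xi_{\bfa,\beta,j}$ for $0\le j\le g$, where the $\xi_{\bfa,\beta,j}\in p^N\Z_p$ are at our disposal. This pair contributes
\[
\sum_{j=0}^k\binom kj\rho^j\mu_jt_m^j(\ell_\bfa+\beta t_m)^{k-j}
\]
to $\sum c_iL_i^k$. Hence $\rho^{-g}\sum c_iL_i^k$ is an affine linear function $A_\rho(\xi)$, and as $\rho\to0$ it converges to the linear map
\[
A_0(\xi)=\sum_{\bfa,\beta}\sum_{j=0}^g\binom kj\xi_{\bfa,\beta,j}t_m^j(\ell_\bfa+\beta t_m)^{k-j}.
\]

We claim that $A_0$ maps onto $V_m(\Q_p)$. Suppose that a linear functional $\Lambda$ annihilates its image. For each $\bfa$, the polynomial $\Lambda((\ell_\bfa+xt_m)^k)$ has degree at most $k$ in $x$, and has a zero of order at least $g+1$ at each of $x=1,\ldots,M_0$. It therefore vanishes identically. Thus $\Lambda$ annihilates each form $t_m^j\ell_\bfa^{k-j}$, and these span $V_m$ by Lemma \ref{l3.1}. This proves the claim.

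When $\rho$ is small enough, it follows that the linear part of $A_\rho$ is surjective, and that $A_\rho$ has a zero with coordinates in $p^N\Z_p$. The forms $\sum c_iL_i^k$ then fill a neighbourhood of $0$, and the lemma follows by homogeneity.
\end{proof}

\section{The proof of Theorems \ref{t1.1} and \ref{t1.2}}
We give each finite dimensional rational vector space $V$ the topology induced by its diagonal embedding in $\prod_vV(\Q_v)$, the product being over all places of $\Q$. By weak approximation, the image of this embedding is dense.

\begin{proof}[The proof of Theorem \ref{t1.1}]
We first shorten the given real solution. Choose a set $J_1$ of at most $r$ indices for which the forms $t_jL_i^{k-1}$ $(i\in J_1)$ span $V_m$. The form $F-\frac12\sum_{i\in J_1}c_iL_i^k$ is a non-negative combination of the forms $c_iL_i^k$ $(1\le i\le s)$, and hence, by Carath\'eodory's theorem, of at most $r$ of them. On absorbing the positive multipliers into the $L_i$, we obtain a non-singular real solution supported on at most $2r$ indices.

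For $m\ge 3$, one has $n_2+(n_2+\ldots+n_m)=S+O_m(k^{m-1})$, and $S\ge k^m/m!$. When $C_m$ is large enough, it follows from \eqref{1.2} and \eqref{4.1} that we may partition the indices into sets $I_1,\ldots,I_m$ and $P$, with
\[
\#I_1=n_2,\quad\#I_l=n_l\quad(2\le l\le m)\quad\text{and}\quad\#P\ge u,
\]
in such a way that the real solution is supported on $P$.

For $2\le l\le m$, apply Theorem \ref{t1.3}, with $l$ in place of $m$, to the coefficients indexed by $I_l$. Denote the resulting data by $\ell_i$ $(i\in I_l)$, $G_l$ and $\Delta_l$, and the left hand side of \eqref{1.3} by $\Phi_l(\bfz)$. Let $\mathscr U_l$ be the set of $G\in W_l(\Q)$ for which the coefficients of $G-G_l$ are less than $1/\Delta_l$ in absolute value, and lie in $\Delta_l\Z_p$ for each prime $p$ dividing $\Delta_l$. This set is open and non-empty. When $G\in\mathscr U_l$, its denominators are coprime to $\Delta_l$. There is thus an arithmetic progression of integers $X\equiv1\pmod{\Delta_l}$ for which $G(t_1,\ldots,t_{l-1},Xt_l)$ is integral. For large $X$, Theorem \ref{t1.3} represents this form as $\Phi_l(\bfz)$, and then $G=\Phi_l(\bfz/X)$. Every element of $\mathscr U_l$ is therefore a value of $\Phi_l$ at a rational point.

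We apply the same argument to $I_1$, taking $l=2$, and retain only the coefficient of $t_2^k$. This shows that the forms $\sum_{i\in I_1}c_i(z_it_1)^k$, with $z_i\in\Q$, include a non-empty open subset $\mathscr U_1$ of $W_1=\Q t_1^k$.

Now $V_m=W_1\oplus\ldots\oplus W_m$. Write $H$ for the sum of $c_i\ell_i^k$ over $i\in I_2\cup\ldots\cup I_m$. Then the summands with $i\notin P$ represent, over $\Q$, every form in the non-empty open set
\[
\mathscr U=H+\mathscr U_1+\ldots+\mathscr U_m\subseteq V_m(\Q).
\]
Choose a finite set $\Sigma$ of places, including $\infty$, and non-empty open sets $\mathscr V_v\subseteq V_m(\Q_v)$ $(v\in\Sigma)$, so that any rational form lying in every $\mathscr V_v$ belongs to $\mathscr U$.

Put $\Psi(\bfL)=\sum_{i\in P}c_iL_i^k$. The values of $\Psi$ at non-singular real points form an open cone containing $F$. When $N$ is a large natural number, there is consequently a non-singular real point $\bfL$ with $N^kF-\Psi(\bfL)\in\mathscr V_\infty$. For each prime $p\in\Sigma$, Lemma \ref{l4.2} supplies a $p$-adic point $\bfL$ with $N^kF-\Psi(\bfL)\in\mathscr V_p$. These conditions are open, so weak approximation gives a non-singular rational point $\bfL$ with
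\begin{equation}\label{5.1}
N^kF-\Psi(\bfL)\in\mathscr U.
\end{equation}
On representing this form by the remaining summands, we obtain a non-singular rational representation of $N^kF$. Dividing each linear form by $N$ completes the proof.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t1.2}]
Consider the representation of $N^kF$ just constructed. For $i\notin I_m$, write $L_i=\ell_i+\zeta_it_m$, with $\ell_i$ free of $t_m$, and put
\[
\Theta(\bfz')=\sum_{i\notin I_m}c_i\bigl((\ell_i+z_i't_m)^k-\ell_i^k\bigr).
\]
Since $F$ is free of $t_m$, one has $\sum_{i=1}^sc_i\ell_i^k=N^kF$, and \eqref{5.1} shows that $-\Theta(\bfzet)\in\mathscr U_m$. Let $X$ be a large member of the arithmetic progression attached above to this element of $\mathscr U_m$. Choose $D\in\N$ so that $D\bfzet$ and the coefficients of $D\Theta$ are integral. With $\eta>0$ small and fixed, we take
\[
\bfz'=X\bfzet+\Delta_mD^k\bfw,\quad\text{where}\quad\bfw\in\Z^{s-n_m}\quad\text{and}\quad|\bfw|\le\eta X.
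\]
The coefficients of $\Theta(\bfz')-\Theta(X\bfzet)$ are then multiples of $\Delta_m$, and $\bfz'/X$ is close to $\bfzet$. Hence $G=-\Theta(\bfz')$ satisfies the hypotheses of Theorem \ref{t1.3}. For each $\bfw$ there are thus $\gg X^{n_m-S}$ integral solutions of $\Phi_m(\bfz'')=-\Theta(\bfz')$ with $|\bfz''|\ll X$.

In all, we obtain $\gg X^{s-S}$ vectors $\bfz=(\bfz',\bfz'')$, with $D\bfz\in\Z^s$ and $|\bfz|\ll X$, for which $\sum c_i(\ell_i+z_it_m)^k=N^kF$. Rescaling $t_m$ affects neither $F$ nor non-singularity. When $\eta$ is small, these solutions are therefore non-singular, on account of the indices in $P$. The forms $N^{-1}\ell_i+Dz_it_m$ then give non-singular solutions of \eqref{1.1}, and the theorem follows on taking $X\asymp B$ suitably.
\end{proof}

\section{The existence of non-singular real solutions}
We finish by justifying the remarks that follow Theorem \ref{t1.1}. By \eqref{4.1}, we may suppose that $s\ge 2r$. Fix real linear forms $\Lambda_1,\ldots,\Lambda_r$ whose $k$-th powers are a basis for $V_m$. Any solution of \eqref{1.1} containing a non-zero multiple of each $\Lambda_j$ is non-singular.

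Suppose first that $k$ is odd, or that at least $r$ coefficients have each sign. Write $F=\sum w_j\Lambda_j^k$. To each $j$ assign its own pair of indices $i,i'$, with $c_ic_{i'}<0$ if $k$ is even. The equation $c_iy^k+c_{i'}y'^k=w_j$ has a real solution with $y\ne0$. We take $L_i=y\Lambda_j$ and $L_{i'}=y'\Lambda_j$, and put all other forms equal to $0$.

Suppose next that $k$ is even, that the $c_i$ are positive, and that $F$ is interior to the convex cone generated by the $k$-th powers of real linear forms. For small $\eta>0$, the form $F-\eta\sum\Lambda_j^k$ also lies in this cone, and so is a sum of $r$ such powers by Carath\'eodory's theorem. After rescaling the linear forms, we again have a non-singular solution of \eqref{1.1}. Finally, the form $(t_1^2+\ldots+t_m^2)^{k/2}$ is a positive multiple of the mean of $(x_1t_1+\ldots+x_mt_m)^k$ over the unit sphere. Any non-zero linear functional that is non-negative on the cone is therefore positive at this form, which is consequently an interior point.

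\end{document}
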